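\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\pf}{{\it Proof.}\hspace{2ex}}
\newcommand{\epfv}{\hspace*{\fill}\rule{1ex}{1.4ex}\vspace{1em}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\md}[1]{\langle #1\rangle}

\title{\bf The Verlinde conjecture for unitary vertex operator algebras without rationality}
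\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish a form of the Verlinde conjecture which allows a continuous spectrum. Let $V$ be a simple vertex operator algebra which is (i) unitary, (ii) strongly local and (iii) strongly finitely generated. Neither rationality nor $C_2$-cofiniteness is assumed. Then the transformation $\tau\mapsto-1/\tau$ diagonalizes the fusion rules of every semisimple rigid tensor category of $C_1$-cofinite $V$-modules, whether these modules are unitary or not. More precisely, the transform of the trace function of such a module $X$ is an integral of trace functions of unitary modules $M$ against $s_X(M)\,d\mu(M)$. Here $\mu$ is a positive measure depending only on $V$, the number $s_X(M)$ is a genus-zero monodromy coefficient, and the functions $s_X$ multiply according to the fusion rules. An integral version of the Verlinde formula follows.
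\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The purpose of this paper is to state and prove the Verlinde conjecture for a general class of vertex operator algebras which may have uncountably many irreducible modules.

Verlinde \cite{V} predicted that in a rational conformal field theory the matrix $S$ of $\tau\mapsto-1/\tau$ brings the fusion rules to diagonal form. Moore and Seiberg \cite{MS} explained this by carrying a pair of fields around the two cycles of a torus. Huang \cite{H2} proved it for simple, self-contragredient, rational, $C_2$-cofinite vertex operator algebras of CFT type.

Computations have long indicated that rationality is not essential. For the Virasoro algebra with $c>1$, the transform of a degenerate character is an integral of characters of Verma modules, and the ratios of the kernels obey the fusion rules \cite{ZZ}. See \cite{JT} for further examples and \cite{DGOT} for the corresponding loop operators. Creutzig and Ridout \cite{CR} proposed a continuous Verlinde formula for logarithmic theories, and Creutzig \cite{C} derived it for certain algebras with free-field realizations. For the non-semisimple $C_2$-cofinite case see \cite{GR} and \cite{Mc}.

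In the examples with continuous spectrum, the modular kernel is read off from explicit character formulas. The general modular invariance theorems, from Zhu's \cite{Z} to the recent ones in \cite{AvEL} and \cite{Liu}, concern finite-dimensional spaces of trace functions. In the unitary case such finiteness is very restrictive: by \cite{DRXZ}, a simple unitary vertex operator algebra with finite-dimensional Zhu algebra is already rational and $C_2$-cofinite (see also \cite{DGRZ}).

We now describe our result. Let $V$ be a simple vertex operator algebra which is (i) unitary, (ii) strongly local in the sense of \cite{CKLW} and (iii) strongly finitely generated. It is conjectured in \cite{CKLW} that (ii) follows from (i). The three conditions hold for Heisenberg algebras and their compact orbifolds, for the unitary Virasoro and $\mathcal W_3$ algebras, for unitary rational vertex operator algebras, and for tensor products of these \cite{CKLW,Lin,CTW,DRXZ,OA}.

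For a module $W$, let $Z_W(v,\tau)$ be its trace function, and put
$$(SZ_W)(v,\tau)=Z_W(\tau^{-L(0)}v,-1/\tau).$$
Let $\widehat V$ be the space of unitary factor modules with a trace, defined in Section 1. If the Zhu algebra $A(V)$ satisfies a polynomial identity, $\widehat V$ is the set of irreducible unitary $V$-modules. Let $\Cc$ be a semisimple rigid tensor category of $C_1$-cofinite $V$-modules (see Section 4), with irreducible objects $W^a$, $a\in\A$, and fusion rules $N_{a_1a_2}^{a_3}$. For $M\in\widehat V$ we define a number $s_a(M)$ by carrying $W^a$ once around $M$ in genus zero. Our main result, Theorem \ref{main}, says that there is a unique positive measure $\mu$ on $\widehat V$ such that
$$SZ_{W^a}=\int_{\widehat V}s_a(M)\,Z_M\,d\mu(M)\qquad(a\in\A),$$
and that $\mu$-almost everywhere
$$s_{a_1}s_{a_2}=\sum_{a_3\in\A}N_{a_1a_2}^{a_3}s_{a_3}.$$
Thus $\mu$ replaces the vacuum row $S_e^b$ of the matrix $S$, and $s_a$ replaces the quotient $S_a^b/S_e^b$.

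For rational $V$ this is the unitary case of Huang's theorem. Non-unitary algebras $V$ are not covered, and rigidity of $\Cc$ is a hypothesis. The modules $W^a$ need not be unitary, so that degenerate fields are included.

The outline of the proof is that of Moore, Seiberg and Huang. In the rational case it rests on differential equations of finite rank on the torus, which are not available here. We replace them in two steps. First, the torus correlation functions of $V$ are positive in the dual channel, and this produces $\mu$. Second, a mode of a vector of weight $d$ has norm $O(N^{d-1/4})$ at energy $N$. The gain of $1/4$ makes the monodromy grow more slowly than any exponential of the energy, so that it can be carried through the trace and the integral.

We take for granted the theory of Zhu's algebra \cite{Z}, of intertwining operators and tensor products \cite{HLZ,H1} and of unitary vertex operator algebras \cite{CKLW}, together with standard facts on von Neumann algebras \cite{BR,D,Sa}.

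Section 1 contains the energy estimates and the definition of $\widehat V$. Positivity is proved in Section 2, which is the only place where (ii) is used. The measure $\mu$ is constructed in Section 3 and the functions $s_a$ in Section 4. Section 5 proves the analogue of the Moore--Seiberg formula, and Section 6 deduces the main theorem and the Verlinde formula.

\paragraph{Notations} $\N$ denotes the nonnegative integers and $\Hh$ the upper half-plane. For $\tau\in\Hh$ we put $q_\tau=e^{2\pi i\tau}$ and take $0<\arg\tau<\pi$. Inner products are antilinear in the first variable. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $V$ and on the vectors of $V$ involved.

\section{Unitary modules and energy estimates}

From now on $V$ is a simple vertex operator algebra of central charge $c$ with the following properties.
\begin{enumerate}
\item[(i)] $V$ is unitary, with PCT operator $\theta$.
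\item[(ii)] $V$ is strongly local: its fields obey polynomial energy bounds, and the von Neumann algebras generated by the fields smeared in disjoint intervals of the circle commute.
\item[(iii)] $V$ is strongly generated by finitely many vectors.
\end{enumerate}

For homogeneous $u\in V$ put $u(k)=u_{\wt u-1+k}$, and extend linearly in $u$. This mode lowers weights by $k$. By (i), $V_{(0)}=\C\one$, $V\cong V'$, and $V$ is spanned by the vectors $L(-1)^ja$ with $a$ quasi-primary and Hermitian, that is, $a(k)^*=a(-k)$. We choose strong generators $a^1,\dots,a^r$ which are Hermitian quasi-primary of positive weight. We write $V_{\le m}=\bigoplus_{n\le m}V_{(n)}$.

Let $\U=\bigoplus_n\U_n$ be the enveloping algebra of the Lie algebra of modes, with $\one(0)=1$ and $\deg u(k)=-k$. It has the involution $u(k)^*=u^\dagger(-k)$, where $u^\dagger=e^{L(1)}(-1)^{L(0)}\theta u$, and $\dagger$ induces an involution of $A(V)=V/O(V)$. There is a homomorphism $x\mapsto[x]$ from $\U_0$ to $A(V)$ which gives the action of $\U_0$ on vectors killed by all $u(k)$, $k>0$. Zhu's products satisfy (see for example \cite[Lemma 4.1]{DRXZ})
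\begin{equation}\label{zhu}
\begin{aligned}
(u*v)(0)&=u(0)v(0)+\sum_{k>0}\bigl(u(-k)v(k)+v(-k)u(k)\bigr),\\
(u\circ v)(0)&=\sum_{k>0}k\bigl(u(-k)v(k)-v(-k)u(k)\bigr).
\end{aligned}
\end{equation}

\begin{lemma}\label{bounded}
Let $D$ be a weak $V$-module with a positive definite invariant Hermitian form and an exhaustive increasing filtration $D^N$, $N\in\Z$. Assume that $D^N=0$ for $N<0$, that $u(k)D^N\subset D^{N-k}$, and that $L(0)$ has norm at most $N+1$ on $D^N$. Then every $x\in\U$ is bounded on $D^N$, by a constant depending only on $x$ and $N$.
\end{lemma}
\pf
We use induction on $N$, and let constants depend on $N$. Since $\|x\eta\|^2=(\eta,x^*x\eta)$, it is enough to treat $x\in\U_0$. For $k>0$ and $\eta\in D^N$, the induction hypothesis gives
$$\|u(k)\eta\|^2=(\eta,u(k)^*u(k)\eta)\lesssim\|\eta\|\,\|u(k)\eta\|.$$
Hence $yu(k)$ is bounded on $D^N$ for all $y\in\U$, and it remains to bound the zero modes. By \eqref{zhu}, the zero modes of $O(V)$ and the operators $(u*v)(0)-u(0)v(0)$ are bounded on $D^N$.

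The associated graded algebra of $A(V)$ for the weight filtration is commutative and generated by the $a^i$. Let $l$ be the least common multiple of their weights, and put $d_0=2rl$. A monomial in the $a^i$ of weight $m\le2d_0$ is a product of two monomials of weight at most $d_0$. Indeed, if $m\ge d_0+rl$, one can split off $2r$ pure powers of weight $l$. Otherwise a maximal factor of weight at most $d_0$ leaves a cofactor of weight less than $rl+l$. So, modulo $O(V)$, the space $V_{\le m}$ for $m\le 2d_0$ is spanned by products $V_{\le i}*V_{\le j}$ with $i,j\le d_0$ and $i+j\le m$.

Fix a unit vector $\eta\in D^N$. Let $\Lambda\ge1$ be minimal such that $\|a(0)\eta\|\le\Lambda^{\wt a}$ for all $a$ in a fixed homogeneous Hermitian basis of the quasi-primary vectors of weights $1,\dots,d_0$. By the last paragraph,
$$|(\eta,w(0)\eta)|\lesssim\Lambda^m\qquad(w\in V_{\le m},\ m\le2d_0).$$
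For a basis vector $a$ of weight $d$ we have $[L(1),a(-1)]=d\,a(0)$, so that
$$d\|a(0)\eta\|^2=(L(-1)a(0)\eta,a(-1)\eta)-(a(1)a(0)\eta,L(1)\eta).$$
The operator $L(-1)$ is bounded on $D^N$, because $L(1)$ and $L(0)$ are. Therefore $\|a(0)\eta\|\lesssim\|a(-1)\eta\|+1$. Moreover $\|a(-1)\eta\|^2=\|a(1)\eta\|^2+(\eta,w(0)\eta)$ for some $w\in V_{\le2d-1}$. Thus $\|a(0)\eta\|\lesssim\Lambda^{d-1/2}$, and the minimality of $\Lambda$ gives $\Lambda\lesssim1$. This bounds the zero modes of the generators, and hence all zero modes.
\epfv

Call a $*$-representation of $A(V)$ by bounded operators on a Hilbert space $E$ {\it admissible} if the matrix $([y_i^*y_j])$ is positive on $E$ for every $n\in\N$ and every finite family $y_i\in\U_n$. Taking $L(-1)$ shows that $[\omega]\ge0$. The module induced from $E$ has a positive semidefinite invariant form. Divide by the radical and complete each level, which Lemma \ref{bounded} permits. We obtain a unitary $\N$-graded weak module $M=\bigoplus_nM(n)$ with $M(0)=E$.

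For $R\in\N$, the same lemma bounds each element of $A(V)$ uniformly in all admissible representations with $\|[\omega]\|\le R$. These are therefore the representations of a separable unital $C^*$-algebra $\mathfrak A_R$. Let $\widehat V$ be the set of extreme tracial states of the algebras $\mathfrak A_R$, regarded as functionals on $A(V)$, with the Borel structure of pointwise convergence.

For $\varphi\in\widehat V$, the algebra $A(V)$ generates a finite factor $\mathcal R$ on the GNS space $E$, and $[\omega]$ is a scalar $h\ge0$. We identify $\varphi$ with the module $M$ built from $E$, and write $h=h_M$. The commutant $\mathcal R'$ acts on $M$ by module endomorphisms.

By (iii), the ordered monomials $y_1,\dots,y_{r_n}\in\U_n$ in the modes $a^i(-k)$, $k>0$, define a map $\mathsf Y:E^{r_n}\to M(n)$ with dense range, and $\log r_n=O(\sqrt n)$. For a bounded operator $T$ on $M(n)$ commuting with $\mathcal R'$, put
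\begin{equation}\label{trace}
\tr_{M(n)}T=\lim_{\epsilon\downarrow0}(\varphi\otimes\Tr)\bigl(\mathsf Y^*T\mathsf Y(\mathsf Y^*\mathsf Y+\epsilon)^{-1}\bigr).
\end{equation}
This is the von Neumann trace, and $|\tr_{M(n)}T|\le\|T\|\tr_{M(n)}1\le r_n\|T\|$. For $T\in\U_0$ it is a Borel function of $M$. If $\mathcal R$ is finite dimensional, then $M$ is a multiple of an irreducible unitary $V$-module $W$, and $\tr$ is the usual trace on $W$ divided by the dimension of the lowest weight space. In particular $V\in\widehat V$.

The next estimate is the basis of Section 4. The recursion on the energy in its proof is a vector-valued form of the argument for linear energy bounds in \cite{BS}.

\begin{prop}\label{energy}
For $M\in\widehat V$ and an integer $N\ge1$, let $P_N$ be the projection onto the vectors of weight at most $N$. For $v\in V_{(d)}$ with $d\ge1$ we have
$$\|P_Nv(k)P_N\|\lesssim N^{d-1/4},$$
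uniformly in $M$, $N$ and $k$.
\end{prop}
\pf
Write $\hat v(k)=P_Nv(k)P_N$, which vanishes for $|k|>N$. Let $\Lambda\ge N$ be minimal such that $\|\sum_kc_k\hat a^i(k)\|\le\Lambda^{\wt a^i}$ for all $i$ and all sequences with $|c_k|\le1$.

We first claim that
\begin{equation}\label{point}
\Bigl\|\sum_k\zeta^k\hat u(k)\Bigr\|\lesssim\Lambda^{\wt u}\qquad(|\zeta|=1)
\end{equation}
for homogeneous $u$. We use induction on the weight, and may take $u=a^i_{-n}u'$ with $n\ge1$. In the normally ordered product for $Y(u,x)$, finitely many raising modes of $a^i$ stand to the right of $Y(u',x)$. Moving them to the left produces fields of smaller weight. After this, $P_N$ can be inserted between the factors. The coefficients of the modes of $a^i$ are $O(N^{n-1})$, and \eqref{point} follows.

Let $a$ be Hermitian quasi-primary of weight $d\ge1$. By skew-symmetry $a_0a\in L(-1)V$. So $[a(k),a(-l)]$ is a finite sum of terms $k^\alpha l^\beta u(k-l)$ with $\wt u\le2d-2$ and $\alpha+\beta+\wt u\le2d-1$. Fix an integer $1\le\kappa\le N$ and let $K=\{\kappa,\dots,2\kappa-1\}$. By \eqref{point}, the Toeplitz matrix $(\hat u(k-l))_{k,l\in K}$ has norm $\lesssim\Lambda^{\wt u}$. Hence the matrix $\Gamma=(P_N[a(k),a(-l)]P_N)_{k,l\in K}$ satisfies
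$$\|\Gamma\|\lesssim\kappa\Lambda^{2d-2}.$$

For $m\le N$, let $\rho(m)$ be the norm of $\eta\mapsto(a(k)\eta)_{k\in K}$ on the vectors of weight at most $m$. If the $\xi_k$ have weight at most $m-\kappa$, then
$$\Bigl\|\sum_{k\in K}a(-k)\xi_k\Bigr\|^2=\sum_{k,l}(a(l)\xi_k,a(k)\xi_l)+(\xi,\Gamma\xi)\le\bigl(\rho(m-\kappa)^2+\|\Gamma\|\bigr)\|\xi\|^2.$$
By duality $\rho(m)^2\le\rho(m-\kappa)^2+\|\Gamma\|$. Iterating, we get
\begin{equation}\label{square}
\sum_{k\in K}\|a(k)\eta\|^2\lesssim N\Lambda^{2d-2}
\end{equation}
for unit vectors $\eta=P_N\eta$. Apply the Cauchy--Schwarz inequality, sum over $\kappa=1,2,4,\dots$ and take adjoints. This gives
\begin{equation}\label{nonzero}
\Bigl\|\sum_{k\ne0}c_k\hat a(k)\Bigr\|\lesssim N\Lambda^{d-1}\qquad(|c_k|\le1).
\end{equation}

To estimate the zero mode take $\kappa=\lceil\sqrt N\,\rceil$. Since $\kappa\|\Gamma\|\lesssim N\Lambda^{2d-2}$, the bound \eqref{square} also holds with $a(-k)$ in place of $a(k)$. The same recursion for the single operator $L(k)$ gives $\|L(\pm k)P_N\|\lesssim N$ for $k\in K$. Now
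$$[L(k),a(-k)]=kd\,a(0)+\sum_{j\ge3}\binom{k+1}{j}(L(j-1)a)(0).$$
By \eqref{point}, the last sum has norm $\lesssim k\Lambda^{d-1}$ on the range of $P_N$. We take matrix coefficients and sum over $k\in K$, obtaining
$$\kappa^2\|\hat a(0)\|\lesssim(\kappa N^2)^{1/2}(N\Lambda^{2d-2})^{1/2}+\kappa^2\Lambda^{d-1}.$$
Thus $\|\hat a(0)\|\lesssim N^{3/4}\Lambda^{d-1}$.

Apply this and \eqref{nonzero} to the generators. The minimality of $\Lambda$ gives $\Lambda\lesssim N$. The proposition now follows for $a$ from \eqref{square} and the bound on $\hat a(0)$. Passing from $a$ to $L(-1)^ja$ multiplies $\hat a(k)$ by $O(N^j)$.
\epfv

We shall work with Huang's geometrically-modified operators \cite{H1,H2}. Let $\mathcal U(x)=(2\pi ix)^{L(0)}e^{-L_+(A)}$ be the change of coordinate used there. On any weak module put
$$\Phi(v,w)=Y(\mathcal U(e^{2\pi iw})v,e^{2\pi iw})=\sum_{k\in\Z}v\md{k}e^{-2\pi ikw},\qquad v\md k=(\mathcal U(1)v)(k).$$
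The product $\Phi(u,w_1)\Phi(v,w_2)$ converges for $\im w_1<\im w_2$, and its Laurent expansion at $w_1=w_2$ is $\Phi(Y(u,w_1-w_2)v,w_2)$. We have $\omega\md0=(2\pi i)^2(L(0)-c/24)$. The identity $\theta\,\mathcal U(x)=\mathcal U(\bar x)(-1)^{L(0)}\theta$ and \cite[Proposition 2.1]{H2} give
\begin{equation}\label{adjoint}
v\md k^*=(\theta v)\md{-k},\qquad\theta\,\Phi(v,w)\,\theta=\Phi((-1)^{L(0)}\theta v,-\bar w),
\end{equation}
the second formula holding on $V$.

The trace function of a $V$-module $W$ is $Z_W(v,\tau)=\Tr_Wv\md0q_\tau^{L(0)-c/24}$. For $M\in\widehat V$ we define $Z_M$ in the same way using \eqref{trace}, and put $\chi_M(\tau)=Z_M(\one,\tau)$. By Proposition \ref{energy}, $Z_M$ converges on $\Hh$.

By a {\it tempered measure} we mean a positive Borel measure on $\widehat V$ multiplied by a complex Borel function, the product $\nu$ satisfying $\int\chi_M(it)\,d|\nu|<\infty$ for all $t>0$. The integral $\int Z_M\,d\nu$ then converges absolutely.

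\begin{lemma}\label{unique}
If $\nu$ is tempered and $\int Z_M\,d\nu=0$, then $\nu=0$.
\end{lemma}
\pf
By uniqueness of Laplace transforms, for every bounded Borel set $\Delta\subset\R$ and every $v\in V$ we have
$$\sum_n\int_{h_M+n\in\Delta}\tr_{M(n)}v(0)\,d\nu=0.$$
Suppose inductively that $\nu$ vanishes on $\{h_M<R-1\}$, and take $\Delta=[R-1,R)$. Only $n=0$ contributes. So the restriction of $\nu$ to $\{h_M\in\Delta\}$ has barycenter $0$ in the dual of $\mathfrak A_R$. The tracial states of $\mathfrak A_R$ form a metrizable Choquet simplex \cite[Theorem 3.1.18]{Sa}, so this restriction is $0$.
\epfv

\section{Genus-one correlation functions and positivity}

By Proposition \ref{energy}, the traces
$$F(v_1,w_1;\dots;v_n,w_n;\tau)=\Tr_V\Phi(v_1,w_1)\cdots\Phi(v_n,w_n)q_\tau^{L(0)-c/24}$$
converge absolutely for $\im w_1<\dots<\im w_n<\im w_1+\im\tau$. Zhu's recursion \cite[Section 4]{Z} needs nothing beyond convergence, and gives the following two properties.
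\begin{enumerate}
\item[(F1)] $F$ extends to a meromorphic function which is symmetric in the pairs $(v_j,w_j)$, has periods $1$ and $\tau$ in each $w_j$, and has poles only where two points are congruent.
\item[(F2)] Its Laurent expansion at $w_1=w_2$ is $F(Y(v_1,w_1-w_2)v_2,w_2;\dots)$.
\end{enumerate}
The formula for $\omega\md0$ gives a third.
\begin{enumerate}
\item[(F3)] $2\pi i\,\partial_\tau F(\cdots)=\int_b^{b+1}F(\omega,w;\cdots)\,dw$ if $0<\im(w_j-b)<\im\tau$ for all $j$.
\end{enumerate}
Define the correlation functions in the dual channel by
$$\widetilde F(v_1,w_1;\dots;\tau)=F(\tau^{-L(0)}v_1,w_1/\tau;\dots;-1/\tau).$$
Their one-point function is $SZ_V$.

\begin{lemma}\label{dual}
The functions $\widetilde F$ satisfy {\rm(F1)--(F3)}.
\end{lemma}
\pf
Only (F3) needs proof. Let the $v_j$ be homogeneous, and integrate $wF(\omega,w;\cdots;\sigma)$ around a period parallelogram with corner $b$ containing the $w_j$. By (F2) and (F3),
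$$\int_b^{b+\sigma}F(\omega,w;\cdots;\sigma)\,dw=2\pi i\Bigl(\sigma\partial_\sigma+\sum_j(w_j\partial_{w_j}+\wt v_j)\Bigr)F(\cdots;\sigma).$$
For $\sigma=-1/\tau$, the chain rule turns this into (F3) for $\widetilde F$.
\epfv

Let $\mathcal H$ be the Hilbert completion of $V$. Let $\M$ be the von Neumann algebra generated by the fields smeared in $I=\{0<w<1/2\}$, and let $\nabla$ be its modular operator with respect to $\one$. We use two known facts.
\begin{itemize}
\item By (ii), the modular conjugation of $\M$ is $\theta$, and $\M'$ is the algebra of the complementary interval \cite[Sections 6 and 8, Appendix B]{CKLW}.
\item For $s>0$ there is a M\"obius transformation mapping $I$ into itself such that the induced endomorphism $\gamma$ of $\M$ satisfies $e^{-sL(0)}\nabla^{1/4}x\one=\nabla^{1/4}\gamma(x)\one$ for $x\in\M$ \cite[Section 3]{BDL}.
\end{itemize}

\begin{lemma}\label{cone}
For $x\in\M$ and $s>0$ we have $\Tr_{\mathcal H}\bigl(\theta x\theta\,x\,e^{-2sL(0)}\bigr)\ge0$.
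\end{lemma}
\pf
To a Hilbert--Schmidt operator $T$ attach the vector $\widehat T\in\mathcal H\otimes\mathcal H$ with $(\xi\otimes\eta,\widehat T)=(\xi,T\theta\eta)$. Then $(\widehat T_1,\widehat T_2)=\Tr T_1^*T_2$. The natural cone $\mathcal P$ of $\M\mathbin{\bar\otimes}\M'$ is the closure of the set of vectors $\sum_{i,j}a_i\theta a_j\one\otimes\theta b_i\theta b_j\one$ with $a_i,b_i\in\M$, and it is self-dual \cite[Section 2.5.4]{BR}. So $\widehat T\in\mathcal P$ if and only if
\begin{equation}\label{cp}
\sum_{i,j}(a_i\theta a_j\one,\,T\,b_i\theta b_j\one)\ge0
\end{equation}
for all finite families $a_i,b_i\in\M$.

Let $T=e^{-sL(0)}$. To check \eqref{cp}, we may assume that the $a_i$ and $b_i$ are entire for the modular group. Put $\tilde a=\nabla^{-1/4}a\nabla^{1/4}$, so that $a_i\theta a_j\one=\nabla^{1/4}\tilde a_i\tilde a_j^*\one$. With $c_i=\gamma(\tilde b_i)\in\M$ and $a_i'=\theta\tilde a_i\theta\in\M'$, the sum in \eqref{cp} equals
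$$\sum_{i,j}(\nabla^{1/2}\tilde a_i\tilde a_j^*\one,c_ic_j^*\one)=\sum_{i,j}(a_j'a_i'^*\one,c_ic_j^*\one)=\Bigl\|\sum_ic_i^*a_i'^*\one\Bigr\|^2.$$
Replacing $a_i$ by $x^*a_i$ shows that $\theta x\theta xT$ also satisfies \eqref{cp}. The trace in the lemma is the inner product of these two vectors of $\mathcal P$.
\epfv

\begin{prop}\label{positive}
For $t>0$, the kernel
$$\widetilde F(\theta u_1,\bar z_1;\dots;\theta u_m,\bar z_m;v_1,w_1;\dots;v_n,w_n;it)$$
is positive semidefinite on the set of finite configurations of vectors of $V$ placed at distinct points of the cylinder $\{0<\im w<t/2\}/\Z$.
\end{prop}
\pf
Put $s=1/t$. By the definition of $\widetilde F$, the assertion is that the kernel
\begin{equation}\label{kernel}
F((-1)^{L(0)}\theta u_1,-\bar z_1;\dots;v_1,w_1;\dots;is)
\end{equation}
is positive on configurations in $\{0<\re w<1/2\}/is\Z$.

Let $P$ be a polynomial in fields smeared with test functions compactly supported in $I$, defined on the smooth vectors of $L(0)$. Elements of $\M'$ which have been smoothed by small rotations preserve this domain and commute with $P$. Hence the closure $\bar P$ is affiliated with $\M$. Let $e_k=1_{[0,k]}(|\bar P^*|)$, and let $x_k\in\M$ be the bounded extension of $e_k\bar P$. On $V$ we have
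$$\theta x_k\theta\,x_k=\theta e_k\theta\,e_k\,\theta P\theta\,P.$$
Lemma \ref{cone}, the energy bounds and dominated convergence give
$$\Tr\bigl(\theta P\theta\,P\,e^{-2\pi sL(0)}\bigr)\ge0.$$
In each monomial of $P$, let the test functions tend to delta functions at distinct points. By \eqref{adjoint}, the kernel \eqref{kernel} is positive on real configurations.

The kernel is antiholomorphic in the $z_j$ and holomorphic in the $w_j$, and each configuration space is connected and has real points. The Hilbert space valued function representing the kernel on real configurations can be continued along any path by its Taylor series, since the norms of its Taylor coefficients are controlled by the Cauchy estimates for the kernel. The continuation still represents the kernel, which is therefore positive everywhere.
\epfv

\section{The transform of the vacuum trace function}

For $t>0$, let $\psi_t(v_1\md{k_1}\cdots v_n\md{k_n})$ be the coefficient of $\prod_je^{-2\pi ik_jw_j}$ in the Fourier expansion of $\widetilde F(v_1,w_1;\dots;v_n,w_n;it)$ in the region $\im w_1<\dots<\im w_n<\im w_1+t$.

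Each component of the Jacobi identity for a module has the form $\sum_jx_j=0$, with a generally infinite sum of elements $x_j\in\U$. Cauchy's theorem and (F2) give
\begin{equation}\label{jacobi}
\sum_j\psi_t(yx_jy')=0
\end{equation}
for all monomials $y,y'$. In particular the commutator formula holds under $\psi_t$, and $\psi_t$ is a functional on $\U$. Periodicity, (F3) and Proposition \ref{positive} give, respectively,
\begin{equation}\label{kms}
\begin{gathered}
\psi_t(xy)=e^{2\pi t\deg y}\psi_t(yx),\qquad\partial_t\psi_t(x)=-2\pi\psi_t\bigl((L(0)-\tfrac c{24})x\bigr),\\
\psi_t(x^*x)\ge0.
\end{gathered}
\end{equation}
Taking $y=L(0)$ shows that $\psi_t$ vanishes on $\U_n$ for $n\ne0$.

\begin{lemma}\label{measures}
For $x\in\U_0$ there is a unique complex Radon measure $m_x$ on $\R$ with
$$\psi_t(x)=\int e^{-2\pi t(E-c/24)}\,dm_x(E)\qquad(t>0),$$
the integral being absolutely convergent. It is supported in $[0,\infty)$. For homogeneous $y$ and $\deg x=-\deg y$ we have $m_{y^*y}\ge0$ and $m_{xy}(\Delta)=m_{yx}(\Delta+\deg y)$.
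\end{lemma}
\pf
The function $f(t)=\psi_t(y^*y)$ is analytic. Apply \eqref{kms} to $yp(L(0))$ for all polynomials $p$. We find that the Hankel matrices $(f^{(i+j)}(t))$ are positive. So $f$ is the bilateral Laplace transform of a positive measure \cite[Chapter VI]{W}. Polarization gives $m_x$ in general, and uniqueness of Laplace transforms gives the translation rule and $m_{L(0)x}=E\,m_x$.

Let $\alpha=m_{L(-1)L(1)}\ge0$. The relation $[L(1),L(-1)]=2L(0)$ reads
$$\alpha(\Delta+1)-\alpha(\Delta)=2\int_\Delta E\,dm_1.$$
If $\Delta\subset(-\infty,0)$ is bounded, it follows that $\alpha(\Delta+1)\le\alpha(\Delta)\le\alpha(\Delta-1)\le\cdots$. This sequence tends to $0$, because the Laplace transform converges. So all its terms vanish, and $m_1(\Delta)=0$. Finally $|m_x(\Delta)|^2\le m_1(\Delta)\,m_{x^*x}(\Delta)$.
\epfv

\begin{prop}\label{plancherel}
There is a positive tempered measure $\mu$ with $SZ_V=\int Z_M\,d\mu$.
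\end{prop}
\pf
Let $\mathcal B$ be the $*$-algebra spanned by symbols $xf$, where $x\in\U$ and $f$ is a bounded Borel function on $\R$ of bounded support, with the rule $fx=xf(\cdot+\deg x)$. Put $\mathsf T(xf)=\int f\,dm_x$ for $x\in\U_0$, and $\mathsf T(xf)=0$ in the other degrees. By Lemma \ref{measures}, $\mathsf T$ is a positive trace. Let $D$ be the quotient of $\mathcal B$ by the null ideal of $\mathsf T$. It is a $\U$-module with a positive definite invariant form, and $f$ acts on it as $f(L(0))$. Write $e_\Delta$ for the indicator function of $\Delta$, and filter $D$ by $D^N=e_{[0,N+1)}D$.

We check that $D$ is a weak $V$-module. Apart from finitely many, the terms $yx_jy'$ in \eqref{jacobi} are multiples of products $\xi_j^*\eta_j$, with coefficients of polynomial growth. Here $\xi_j=u(j+k)y^*$ and $\eta_j=v(j+l)y'$, and $u,v,k,l$ take finitely many values. The numbers $\psi_t(\xi_j^*\xi_j)$ and $\psi_t(\eta_j^*\eta_j)$ are Fourier coefficients of analytic functions, and they decay exponentially as $j\to\infty$. Since $2|m_{\xi^*\eta}|\le m_{\xi^*\xi}+m_{\eta^*\eta}$, we may invert the Laplace transform in \eqref{jacobi} term by term. We get $\sum_jm_{yx_jy'}=0$, and this is the Jacobi identity on $D$.

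By Lemma \ref{bounded}, left multiplications are bounded, so $D$ is a Hilbert algebra. Let $\mathcal K$ be its completion. The trace $\mathsf T$ extends to a normal semifinite trace on the von Neumann algebra $\mathfrak N$ of left multiplications \cite[Part I, Chapter 6]{D}. The vectors of bounded energy in $\mathcal K$ form a weak $V$-module.

Let $p\in\mathfrak N$ be the projection onto the joint kernel of the operators $u(k)e_\Delta$ with $k>0$ and $\Delta$ bounded. It commutes with all $e_\Delta$ and $v(0)e_\Delta$. For $\Delta\subset[0,R]$, the space $pe_\Delta\mathcal K$ is an admissible representation of $A(V)$. So $\varphi_\Delta(v)=\mathsf T(v(0)pe_\Delta)$ is a positive trace on $\mathfrak A_R$. Decompose the traces $\varphi_{[0,R]}$ into extreme ones. Since $[\omega]$ is central, the decompositions are compatible, and they give a positive measure $\mu$ with
$$\varphi_\Delta=\int_{h_M\in\Delta}\tr_{M(0)}\,d\mu.$$

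Let $p_n$ be the projection onto the closed span of the spaces $\U_npe_\Delta\mathcal K$. Elements of negative degree kill $pe_\Delta\mathcal K$, so the $p_n$ are mutually orthogonal. Their sum is $1$. Otherwise a nonzero vector of bounded energy orthogonal to all their ranges could be lowered to a nonzero vector which lies in $p\mathcal K$ and is orthogonal to it.

Let $\mathsf Y$ be the row $(y_1pe_\Delta,\dots,y_{r_n}pe_\Delta)$. Then $p_ne_{\Delta+n}$ is the strong limit of $\mathsf Y(\mathsf Y^*\mathsf Y+\epsilon)^{-1}\mathsf Y^*$ as $\epsilon\downarrow0$. The trace property, \eqref{trace} and dominated convergence give
$$\mathsf T(xp_ne_{\Delta+n})=\int_{h_M\in\Delta}\tr_{M(n)}x\,d\mu\qquad(x\in\U_0).$$
Hence $m_x(\Delta)=\sum_n\int_{h_M+n\in\Delta}\tr_{M(n)}x\,d\mu$. Now take Laplace transforms. The case $x=1$ shows that $\mu$ is tempered, and the case $x=v\md0$ gives the formula.
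\epfv

\section{Monodromy of genus-zero correlation functions}

Let $\Cc$ be a full subcategory of the category of $V$-modules with the following properties.
\begin{enumerate}
\item[(a)] Its objects are finite direct sums of irreducible $C_1$-cofinite modules. It contains $V$ and is closed under direct sums, direct summands and contragredients.
\item[(b)] For $X,W\in\Cc$ there are $X\boxtimes W\in\Cc$ and an intertwining operator $\Y_\boxtimes$ of type $\binom{X\boxtimes W}{X\;W}$ through which every logarithmic intertwining operator from $X$ and $W$ to an $\N$-gradable generalized module factors uniquely.
\item[(c)] Products and iterates of intertwining operators in $\Cc$ converge and are associative, and the resulting tensor category \cite{HLZ} is rigid.
\end{enumerate}
This is what we mean by a semisimple rigid tensor category of $C_1$-cofinite modules. By \cite{Mi}, it suffices to test (b) on $C_1$-cofinite targets. The dual of $X$ is its contragredient $X'$.

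Fix an irreducible $X\in\Cc$, of lowest weight $h_X\in\C$, and a nonzero intertwining operator $\Y$ of type $\binom V{X\;X'}$. The operator
$$\Y^{\rm op}(x',z)x=e^{zL(-1)}\Y(x,e^{\pi i}z)x'$$
defines an evaluation morphism $X'\boxtimes X\to V$. Let $\iota:V\to X\boxtimes X'$ be the corresponding coevaluation.

Let $M\in\widehat V$. By a {\it form} on $M$ we mean a matrix of bounded operators $M(n)\to M(m)$ commuting with $\mathcal R'$. Consider the series of forms
$$B(x,x';z)=\Phi(\Y(x,z)x',0)\qquad(x\in X,\ x'\in X').$$
Let $g(w)$ be a rational function of $e^{2\pi iw}$ whose poles in $\C$ are congruent to $0$ or $z$ modulo $\Z$. Let $\sum_kg^\pm_ke^{2\pi ikw}$ be its expansions as $\im w\to\pm\infty$, and for $a\in V$ put $a[g^\pm]=\frac1{2\pi i}\sum_kg_k^\pm a\md k$. The Jacobi identities for $\Y$ and for $M$ give
\begin{multline}\label{ward}
B\bigl(\Res_ug(z+u)Y(a,u)x,x';z\bigr)+B\bigl(x,\Res_ug(u)Y(a,u)x';z\bigr)\\
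=a[g^-]B(x,x';z)-B(x,x';z)a[g^+].
\end{multline}
Each matrix entry of this identity involves only finite sums.

\begin{prop}\label{growth}
The entries of $B(x,x';z)$ converge for small $z\ne0$ and continue analytically along every path in $\C\setminus\Z$. There is $\epsilon\in(0,1)$, depending only on $X$, with the following property. For $\delta>0$, and for $z$ in a compact subset of the universal cover of $\{2\pi|\im z|<\delta\}\setminus\Z$, the diagonal entries satisfy
$$\|B(x,x';z)_{nn}\|\le C\exp\bigl(2\delta n+C(h_M+n+1)^{1-\epsilon}\bigr),$$
with $C$ independent of $M$, $n$ and $z$.
\end{prop}
\pf
Grade $X\otimes X'$ by the sum $\ell$ of the levels, and let $B_\ell$ be the restriction of $B$ to level $\ell$. By $C_1$-cofiniteness there is $\ell_0$ such that each level $\ell>\ell_0$ is spanned by vectors $a_{-1}x\otimes x'$ and $x\otimes a_{-1}x'$ with $d=\wt a\ge1$. Use \eqref{ward} with $g(w)=\pi\cot\pi(w-z)$ in the first case and $g(w)=\pi\cot\pi w$ in the second. It expresses $B_\ell$ as a sum of terms of two kinds:
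\begin{enumerate}
\item[(1)] values of $B_{\ell-j}$, $j\ge1$, multiplied by periodic scalar functions of $z$ whose only poles are at the integers and have order at most $j$;
\item[(2)] values of $a[g^-]B_{\ell-d}-B_{\ell-d}\,a[g^+]$, where $g_k^\pm=0$ for $\pm k<0$ and $|g_k^\pm|\le2\pi e^{2\pi|k||\im z|}$.
\end{enumerate}
Since $\partial_zB(x,x';z)=B(L(-1)x,x';z)$, we obtain a linear differential system for $B_0,\dots,B_{\ell_0}$. The higher $B_\ell$ are determined by these, and it is enough to treat $\ell\le\ell_0$.

Put $T=e^{-\delta(L(0)-h_M)}P_N$ and $\widehat B=TBT$. For $k\ge0$ we have
$$Ta\md{-k}=e^{-\delta k}P_Na\md{-k}P_N\,T,\qquad a\md kT=e^{-\delta k}\,T\,P_Na\md kP_N.$$
So the system closes on $\widehat B_0,\dots,\widehat B_{\ell_0}$. By Proposition \ref{energy}, the coefficients of kind (2) have norm $O(N^{d-1/4})$ on closed substrips of $2\pi|\im z|<\delta$, and $d\le\ell_0+1$. Put $\epsilon=1/(4\ell_0+4)$ and $\Lambda=C_0N^{1-\epsilon}$, with $C_0$ so large that the disc $|z|\le2/C_0$ lies in the strip and has radius at most $1/2$. The coefficients of kind (2) are then $O(\Lambda^d)$.

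For the unknowns $U=(z^\ell\widehat B_\ell)$ the system reads $zU'=A(z)U$. Here $A$ is holomorphic and uniformly bounded on $|z|\le2/\Lambda$, and $A(0)$ is a finite scalar matrix independent of $M$ and $N$. Our formal solution is $U=z^{-2h_X}\sum_{k\ge0}U_k(\Lambda z)^k$, where
$$(k-2h_X-A(0))U_k=\sum_{j\ge1}A_jU_{k-j},\qquad\|A_j\|=O(2^{-j}).$$
Hence $\|U_k\|\le C(2/3)^k\max_{j<k_0}\|U_j\|$, with $C$ and $k_0$ independent of $M$ and $N$. The first $k_0$ coefficients come from finitely many fixed vectors of $V$, so they are bounded by a power of $N$. Thus the series converges, and $\widehat B$ is bounded by a power of $N$ for $|z|=1/\Lambda$ and bounded $\arg z$. For fixed $N$ the system is holomorphic on $\C\setminus\Z$, which gives the continuation.

Join the circle $|z|=1/\Lambda$ to the given compact set by paths of bounded length which stay at distance at least a constant times $1/\Lambda$ from $\Z$. Along these paths the system for $(\Lambda^{-\ell}\widehat B_\ell)$ has norm $O(\Lambda)$. Gronwall's inequality gives $\|\widehat B\|\le Ce^{C\Lambda}$. It remains to take $N=\lfloor h_M\rfloor+n+1$.
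\epfv

Start at small negative $z$, with $\log z=\log|z|+\pi i$, and continue $B$ along the real axis to $z=-1+y$, with $y>0$ and $\log y$ real. The point carrying $x$ has then travelled once around the cylinder.

\begin{prop}\label{loop}
There is a linear map $f_M$ from $X\boxtimes X'$ to the forms on $M$ such that
$$B(x,x';-1+y)=f_M(\Y_\boxtimes(x,y)x').$$
Moreover, there is a number $s_X(M)$ such that
$$f_M(\iota(v))=s_X(M)\,\Phi(v,0)\qquad(v\in V).$$
\end{prop}
\pf
The system above is periodic. So $-1$ is a regular singular point whose residue is the finite scalar matrix $A(0)$. By the method of Frobenius, $B(x,x';-1+y)$ is a series in $y^\alpha(\log y)^k$, with $k$ bounded and $\alpha$ in finitely many classes modulo $\Z$. By (1) and (2) in the last proof, there is $\alpha_0\in\R$ such that
\begin{equation}\label{exponents}
\re\alpha\ge\alpha_0-\ell\quad\text{for all exponents occurring in }B_\ell.
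\end{equation}
The identities \eqref{ward} persist under analytic continuation.

Call a form $\beta$ {\it local} if for each $a\in V$ we have $(e^{2\pi iw}-1)^K[\Phi(a,w),\beta]=0$ for some $K$. Then $\Phi(a,w)\beta$ and $\beta\Phi(a,w)$ are expansions of one rational function of $e^{2\pi iw}$. Let $Y(a,w)\beta$ be its Laurent expansion at $w=0$. The function $\Phi(a,w_1)\Phi(b,w_2)\beta$ is likewise rational and symmetric, with poles of bounded order along $w_1=0$, $w_2=0$ and $w_1=w_2$, and with the usual expansion at $w_1=w_2$. So the local forms constitute a weak $V$-module. (This is the construction behind the compatibility condition of \cite{HLZ}.) If $g$ has poles only at the integers, then
$$\Res_wg(w)Y(a,w)\beta=a[g^-]\beta-\beta a[g^+].$$

Take $g=(e^{2\pi iw}-1)^Ke^{2\pi ikw}$ in \eqref{ward}. By \eqref{exponents}, a given power of $y$ does not occur on the left when $K$ is large, whatever $k$ is. So all coefficients of $B(x,x';-1+y)$ are local.

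Next let $m,l\in\Z$. The Jacobi identity for $B$, as an intertwining operator with values in the local forms, is the identity \eqref{ward} for $g=w^m(w-y)^l$, with the right-hand side read as $\Res_wg(w)Y(a,w)B$ and expanded in powers of $y$. We know it for
$$g=p\cdot(e^{2\pi iw}-1)^m(e^{2\pi i(w-y)}-1)^l,$$
where $p$ is any polynomial in $y$ and $e^{2\pi iw}-1$. We can choose $p$ so that this differs from $w^m(w-y)^l$ by terms $w^{m+i}(w-y)^ly^j$ with $i,j\ge0$ and $i+j$ as large as we please. Such terms do not contribute to a given power of $y$. On the left this follows from \eqref{exponents}, and on the right from lower truncation.

Thus $B(\cdot,\cdot\,;-1+y)$ is a logarithmic intertwining operator. Its coefficients span a generalized module, which is $\N$-gradable by \eqref{exponents}. Property (b) provides a module map $f_M$ as required.

The form $\beta=f_M(\iota(\one))$ is killed by $a_j$ for all $a\in V$ and $j\ge0$. So it commutes with all modes, and $f_M(\iota(v))=v_{-1}\beta=\Phi(v,0)\beta$. On $M(0)$ it commutes with both $\mathcal R$ and $\mathcal R'$, so it is a scalar there. Since $M(0)$ generates $M$, it is a scalar on $M$.
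\epfv

Rescaling $\Y$ rescales $\iota$ inversely, so $s_X(M)$ depends only on $X$ and $M$.

By the proposition, no logarithms occur in $B(x,x';-1+y)$, and its exponents lie in finitely many classes modulo $\Z$ which do not depend on $M$. A polynomial in the monodromy separates these classes. Each coefficient is therefore an integral of $B$ over a fixed compact arc in the universal cover of a small circle. In particular, {\it taking coefficients commutes with locally uniformly convergent sums and with dominated integrals}. Applying this remark to the entry $n=0$ and to $v=\one$, we see that $s_X$ is a Borel function and that
\begin{equation}\label{sbound}
|s_X(M)|\le C\exp\bigl(C(h_M+1)^{1-\epsilon}\bigr).
\end{equation}
So multiplication by $s_X$ preserves tempered measures.

\section{A Moore--Seiberg formula with continuous spectrum}

The path used to define $s_X$ is a spatial cycle of the torus with modulus $\tau$, and a time cycle of the torus with modulus $-1/\tau$. Comparing the two descriptions gives the following theorem.

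\begin{thm}\label{ms}
Let $X$ and $W$ be irreducible objects of $\Cc$. Suppose that $Z_W$ converges on $\Hh$ and that $SZ_W=\int Z_M\,d\nu$ with $\nu$ tempered. Then $Z_{X\boxtimes W}$ converges on $\Hh$ and
$$SZ_{X\boxtimes W}=\int s_X(M)\,Z_M\,d\nu(M).$$
\end{thm}
\pf
For homogeneous $x\in X$ and $x'\in X'$ put
$$G(x,x';z,\tau)=\int\sum_{n\in\N}\tr_{M(n)}B(x,x';z)_{nn}\,q_\tau^{h_M+n-c/24}\,d\nu(M).$$
In Proposition \ref{growth} we may take any $\delta<\pi\im\tau$. The integrand is then bounded, locally uniformly, by a constant times $\chi_M(it)$ for some $t>0$. So $G$ is a multivalued holomorphic function on the set where $|\im z|<\frac12\im\tau$ and $z\notin\Z$. Its expansion at $z=0$ is $(SZ_W)(\Y(x,z)x',\tau)$.

Fix a homogeneous $v\in V$. The coefficients of $\Y_\boxtimes$ span $X\boxtimes X'$, so we can write
\begin{equation}\label{iota}
\iota(v)=\sum_j[y^{\alpha_j}]\,\Y_\boxtimes(x_j,y)x_j',\qquad\wt x_j+\wt x_j'+\alpha_j=\wt v,
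\end{equation}
where $[y^\alpha]$ denotes the coefficient of $y^\alpha$. By Proposition \ref{loop} and the remark after it,
\begin{equation}\label{aside}
\sum_j[y^{\alpha_j}]\,G(x_j,x_j';-1+y,\tau)=\int s_X(M)Z_M(v,\tau)\,d\nu.
\end{equation}

We now compute the left-hand side in the other channel. Put $\sigma=-1/\tau$ and
$$H(x,x';\zeta,\sigma)=\tau^{\wt x+\wt x'}G(x,x';\tau\zeta,\tau).$$
The segment $-1<z<0$, with the branch chosen in Section 4, becomes the segment from $0$ to $\sigma$. This determines a single-valued branch of $H$ on
$$\Omega=\{(\zeta,\sigma)\mid\sigma\in\Hh,\ \zeta=\alpha\sigma+\beta,\ 0<\alpha<1,\ -\tfrac12<\beta<\tfrac12\}.$$
Near $\zeta=0$ it equals $Z_W(\Y(x,\zeta)x',\sigma)$, with $0<\arg\zeta<\pi$.

For $m\in\Z$, the set of $(\zeta,\sigma)\in\Omega$ with $(\zeta,\sigma+m)\in\Omega$ is cut out by $|\beta-m\alpha|<1/2$. It is connected and reaches $\zeta=0$. On it, therefore,
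$$H(x,x';\zeta,\sigma+m)=e^{2\pi im(h_W-c/24)}H(x,x';\zeta,\sigma).$$
Since $\alpha<1$, the translates of $\Omega$ under $\sigma\mapsto\sigma+m$ cover the region $0<\im\zeta<\im\sigma$. So $H$ extends holomorphically to this region, and has a Fourier expansion $\sum_ng_n(\zeta)q_\sigma^{h_W+n-c/24}$ with $g_n$ holomorphic on $\Hh$. For small $\zeta$,
$$g_n(\zeta)=\Tr_{W_{(h_W+n)}}\Phi(\Y(x,\zeta)x',0).$$

For an intertwining operator $\Y_k$ put $\Phi_k(u,w)=\Y_k(\mathcal U(e^{2\pi iw})u,e^{2\pi iw})$, with $\log e^{2\pi iw}=2\pi iw$. By \cite[Section 1]{H1}, an associativity relation for intertwining operators passes to the operators $\Phi_k$, for small $w_1-w_2$ with argument in $(-\pi,0)$. We use this twice. First,
$$\Phi(\Y(x,\zeta)x',0)=\Phi(\Y^{\rm op}(x',e^{-\pi i}\zeta)x,\zeta)=\Phi_1(x',0)\Phi_2(x,\zeta)$$
on $W$. Here $\Y_2$ is the canonical operator of type $\binom{X\boxtimes W}{X\;W}$, and $\Y_1$ corresponds to the morphism $X'\boxtimes(X\boxtimes W)\to W$ given by the evaluation. Second,
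\begin{equation}\label{second}
\Phi_2(x,\eta)\Phi_1(x',0)=\Phi_3(\Y_\boxtimes(x,\eta)x',0)
\end{equation}
on $X\boxtimes W$. Here $\Y_3$ corresponds to the morphism $(X\boxtimes X')\boxtimes(X\boxtimes W)\to X\boxtimes W$ which evaluates the two middle factors. The rigidity axiom says that
\begin{equation}\label{rigid}
\Y_3(\iota(v),\cdot)=Y_{X\boxtimes W}(v,\cdot).
\end{equation}

By the first relation,
$$H=q_\sigma^{-c/24}\sum_{n\in\N}\sum_\lambda c_{\lambda,n}\,e^{2\pi i\lambda\zeta}\,e^{2\pi i(h_W+n)(\sigma-\zeta)}.$$
Here $\lambda$ runs over the weights of $X\boxtimes W$, and $c_{\lambda,n}$ is the trace of the composite $W_{(h_W+n)}\to(X\boxtimes W)_{(\lambda)}\to W_{(h_W+n)}$ of the components of $\Phi_2(x,0)$ and $\Phi_1(x',0)$. The weights $\lambda$ lie in finitely many classes modulo $\Z$, which are separated by polynomials in the shift $\zeta\mapsto\zeta+1$. Up to a monomial factor, the part belonging to one class is a holomorphic function of $(e^{2\pi i\zeta},e^{2\pi i(\sigma-\zeta)})$ on a product of two punctured unit discs, and the double series is its Laurent series. So the double series converges absolutely.

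We may therefore sum over $n$ first. Put $\zeta=\sigma+\eta$ and use the cyclicity of the trace:
\begin{equation}\label{cyclic}
H(x,x';\sigma+\eta,\sigma)=\sum_\lambda q_\sigma^{\lambda-c/24}\Tr_{(X\boxtimes W)_{(\lambda)}}\Phi_2(x,\eta)\Phi_1(x',0)
\end{equation}
for $-\im\sigma<\im\eta<0$.

For $\sigma$ in a compact set, the left-hand side of \eqref{cyclic} continues to the universal cover of a small punctured disc in $\eta$, because it equals $\tau^{\wt x+\wt x'}G(x,x';-1+\tau\eta,\tau)$. Positive $y=\tau\eta$ corresponds to $\arg\eta=-\arg\tau\in(-\pi,0)$, so the branches in \eqref{aside} and \eqref{second} agree. Define
$$Q(\sigma)=\sum_j[\eta^{\alpha_j}]\,H(x_j,x_j';\sigma+\eta,\sigma).$$
This function is holomorphic on $\Hh$, and by \eqref{iota} and \eqref{aside}
$$Q(-1/\tau)=\tau^{\wt v}\int s_X(M)Z_M(v,\tau)\,d\nu.$$

At fixed $\eta$, the function \eqref{cyclic} is annihilated by a polynomial with simple roots in the shift $\sigma\mapsto\sigma+1$. Its coefficient of $q_\sigma^{\lambda-c/24}$ is given by an integral over a compact segment in $\sigma$. Both operations commute with $[\eta^\alpha]$. So $Q$ has a convergent expansion in the powers $q_\sigma^{\lambda-c/24}$ on all of $\Hh$. By \eqref{second}, \eqref{iota} and \eqref{rigid}, its coefficients are
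$$\Tr_{(X\boxtimes W)_{(\lambda)}}\Phi_3(\iota(v),0)=\Tr_{(X\boxtimes W)_{(\lambda)}}v\md0.$$
Thus $Q(\sigma)=Z_{X\boxtimes W}(v,\sigma)$, and the theorem follows.
\epfv

\section{Diagonalization of the fusion rules and the Verlinde formula}

Let $W^a$, $a\in\A$, represent the irreducible objects of $\Cc$, with $W^e=V$ and $W^{a'}\cong(W^a)'$. Let $N_{a_1a_2}^{a_3}$ be the dimension of the space of intertwining operators of type $\binom{W^{a_3}}{W^{a_1}W^{a_2}}$, and write $s_a=s_{W^a}$. We come to the main result.

\begin{thm}\label{main}
Let $V$ be a simple vertex operator algebra satisfying {\rm(i)--(iii)}, and let $\Cc$ satisfy {\rm(a)--(c)}. Then the trace functions $Z_{W^a}$ converge on $\Hh$, and there is a unique tempered measure $\mu$ on $\widehat V$ such that
\begin{equation}\label{smain}
Z_{W^a}(\tau^{-L(0)}v,-1/\tau)=\int_{\widehat V}s_a(M)\,Z_M(v,\tau)\,d\mu(M)
\end{equation}
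for all $a\in\A$ and $v\in V$. This measure is positive and does not depend on $\Cc$. The functions $s_a$ are linearly independent modulo $\mu$-null functions, and $\mu$-almost everywhere
\begin{equation}\label{diag}
s_{a_1}s_{a_2}=\sum_{a_3\in\A}N_{a_1a_2}^{a_3}\,s_{a_3}.
\end{equation}
In other words, $\tau\mapsto-1/\tau$ carries the fusion matrix $(N_{aa_1}^{a_2})$ to multiplication by $s_a$, simultaneously for all $a\in\A$.
\end{thm}
\pf
Take $\mu$ from Proposition \ref{plancherel}. Theorem \ref{ms} with $W=V$ gives convergence and \eqref{smain}. Since $s_e=1$ by definition, $\mu$ is unique by Lemma \ref{unique}.

By \eqref{sbound}, the measure $s_{a_2}\mu$ is tempered. So Theorem \ref{ms} applies to $X=W^{a_1}$ and $W=W^{a_2}$, and gives
$$\int s_{a_1}s_{a_2}Z_M\,d\mu=SZ_{W^{a_1}\boxtimes W^{a_2}}=\sum_{a_3}N_{a_1a_2}^{a_3}\int s_{a_3}Z_M\,d\mu.$$
Lemma \ref{unique} now gives \eqref{diag}.

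A linear relation among the $s_a$ would give one among the $Z_{W^a}$. Its leading term would be a relation among the characters of inequivalent finite-dimensional simple $A(V)$-modules, which is impossible.
\epfv

Since the $s_a$ are linearly independent, the modular transformation determines the fusion rules. When the weights are positive there is a closed formula.

\begin{thm}
In the situation of Theorem \ref{main}, suppose that the lowest weight of $W^a$ has positive real part for every $a\ne e$. Then
\begin{equation}\label{verlinde}
N_{a_1a_2}^{a_3}=\lim_{t\downarrow0}\frac{\displaystyle\int s_{a_1}(M)\,s_{a_2}(M)\,s_{a_3'}(M)\,\chi_M(it)\,d\mu(M)}{\displaystyle\int\chi_M(it)\,d\mu(M)}.
\end{equation}
\end{thm}
\pf
Let $W=W^{a_1}\boxtimes W^{a_2}\boxtimes W^{a_3'}$. By \eqref{smain} and \eqref{diag}, the quotient equals $Z_W(\one,i/t)/Z_V(\one,i/t)$. As $t\downarrow0$ this tends to the multiplicity of $V$ in $W$, which is $N_{a_1a_2}^{a_3}$.
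\epfv

If $V$ is rational, then $s_a(W^b)=S_a^b/S_e^b$, and the probability measures proportional to $\chi_M(it)\,d\mu$ converge to the weights $(S_e^b)^2$. So \eqref{verlinde} is the usual Verlinde formula.

For an example with continuous spectrum, let $V$ be the Virasoro vertex operator algebra with $c=1+6(b+b^{-1})^2>1$ and $b^2\notin\mathbb Q$. The degenerate modules $W^{m,n}$, $m,n\ge1$, generate a category $\Cc$ as above \cite{CJORY}. Write $h_M=(c-1)/24+P^2$. Comparison with the known transformation of the characters \cite{ZZ} gives
$$d\mu=4\sqrt2\,\sinh(2\pi bP)\sinh(2\pi P/b)\,dP\quad(P>0),$$
$$s_{m,n}=\frac{\sinh(2\pi mbP)\,\sinh(2\pi nP/b)}{\sinh(2\pi bP)\,\sinh(2\pi P/b)},$$
and \eqref{diag} is the Clebsch--Gordan rule for $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. In this example no object of $\Cc$, not even $V$, lies in the support of $\mu$.

\end{document}
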